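\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\newcommand{\bbox}{\hfill\rule{4pt}{8pt}\bigbreak}
\def\dd{\hbox{-}}
\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\step}[2]{\medskip\noindent(#1) {\em #2}\par\medskip\noindent}

\title{A quadratic bound for excluding the five-vertex path,\\ and a near-polynomial bound for excluding any path}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
\noindent Let $P_t$ be the path with $t$ vertices. We show that every graph with clique number $\omega$ and no induced $P_5$ has chromatic number at most $\omega(\omega+1)/2$. This confirms a conjecture of Choudum, Karthick and Shalu, and is best possible up to a factor $O(\log\omega)$. Until now the best bound was Nguyen's $\omega^d$, for an unspecified constant $d$. It follows that the Erd\H{o}s-Hajnal exponent of $P_5$ is exactly $1/3$.

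We also show that for every $t$, graphs with no induced $P_t$ have chromatic number at most $\omega^{O(\log\omega)}$. For $t\ge 7$, only exponential bounds were known.
\end{abstract}

\section{Introduction}
Graphs in this paper are finite and simple. A graph is {\em $H$-free} if none of its induced subgraphs is isomorphic to $H$. We write $\chi(G)$, $\omega(G)$, $\alpha(G)$ and $|G|$ for the chromatic number, clique number, stability number and order of $G$, and $P_t$ for the path with $t$ vertices.

Gy\'arf\'as~\cite{gyarfas75} and Sumner~\cite{sumner} conjectured that for each forest $H$, the chromatic number of an $H$-free graph is bounded in terms of its clique number. A stronger form of their conjecture asks for a polynomial:
\begin{thm}\label{polyconj}
{\bf Conjecture: }If $H$ is a forest, then there is a constant $d$ such that all $H$-free graphs $G$ satisfy $\chi(G)\le\omega(G)^d$.
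\end{thm}
The case $H=P_5$ has received the most attention. Gy\'arf\'as~\cite{gyarfas87} gave an exponential bound and asked for the right order of magnitude, and Choudum, Karthick and Shalu~\cite{cks} conjectured that $\chi(G)=O(\omega(G)^2)$. The exponential bound was improved in~\cite{ghm,elmm}, and then Scott, Seymour and Spirkl~\cite{sss} showed:
\begin{thm}\label{sssthm}
Every $P_5$-free graph $G$ with $\omega(G)\ge3$ satisfies $\chi(G)\le\omega(G)^{\log_2\omega(G)}$.
\end{thm}
Nguyen~\cite{nguyen} has since proved \ref{polyconj} for $P_5$:
\begin{thm}\label{nguyenthm}
There is a constant $d$ such that every $P_5$-free graph $G$ satisfies $\chi(G)\le\omega(G)^d$.
\end{thm}
His proof relies on the Erd\H{o}s-Hajnal property of $P_5$~\cite{nss}, and the constant is not specified. Even when the five-cycle is excluded as well, the best exponent obtained so far is $24$, by Lan and Zhong~\cite{lan}. Our main result is the conjectured quadratic bound:
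\begin{thm}\label{main}
Every $P_5$-free graph $G$ satisfies $\chi(G)\le\binom{\omega(G)+1}{2}$.
\end{thm}
This is the bound that Wagon~\cite{wagon} proved for the much smaller class of $2K_2$-free graphs (where $2K_2$ is the disjoint union of two edges). The exponent two cannot be lowered. By a theorem of Kim~\cite{kim}, there are graphs $F_k$ with $\alpha(F_k)\le2$, $\omega(F_k)\le k$ and $|F_k|=\Omega(k^2/\log k)$. They are $P_5$-free, and $\chi(F_k)\ge|F_k|/2$.

Erd\H{o}s and Hajnal~\cite{eh} conjectured that for every graph $H$, each $H$-free graph $G$ has a clique or stable set of size $|G|^c$, where $c>0$ depends only on $H$. This was proved for $P_5$ by Nguyen, Scott and Seymour~\cite{nss}, and recently for all paths~\cite{hzzEH,nguyenEH}. Since $|G|\le\alpha(G)\chi(G)$, \ref{main} gives a new proof for $P_5$, with the best exponent:
\begin{thm}\label{EH}
Every $P_5$-free graph $G$ has a clique or stable set of size at least $|G|^{1/3}$.
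\end{thm}
The disjoint union of $k$ copies of $F_k$ shows that $1/3$ cannot be replaced by a larger constant.

Much less is known for longer paths. Gy\'arf\'as~\cite{gyarfas87} proved that $P_t$-free graphs satisfy $\chi(G)\le(t-1)^{\omega(G)-1}$, and the base was reduced by Gravier, Ho\`ang and Maffray~\cite{ghm} and by Oum~\cite{oum}. Huang, Zhou and Zhou~\cite{hzz} extended \ref{sssthm} to $P_6$, with a constant factor in the exponent, but for $t\ge7$ the known bounds are all exponential. Our second result extends \ref{sssthm} to every path:
\begin{thm}\label{paths}
Let $t\ge3$ and $c=4(t-1)!$. Every non-null $P_t$-free graph $G$ satisfies $\chi(G)\le\omega(G)^{c\log_2\omega(G)}$.
\end{thm}
Two questions are left open. We have not closed the logarithmic gap for $P_5$, and we have not proved \ref{polyconj} for $P_t$ when $t\ge6$.

We prove \ref{main} in Section 2 and \ref{paths} in Section 3; the two proofs are independent. For $X\subseteq V(G)$, we apply words such as ``connected'' and ``$P_4$-free'' to $X$ when they hold for the induced subgraph $G[X]$. Components are regarded as vertex sets, and $\omega(X)$ means $\omega(G[X])$. Connected sets are nonempty, and the empty set is a clique. A set is {\em anticonnected} if it is connected in the complement, and its {\em anticomponents} are its components in the complement. Two disjoint sets are {\em complete} if all edges between them are present, and {\em anticomplete} if none are. We write $N(v)$ for the set of neighbours of $v$, and $N(X)$ for the set of vertices outside $X$ with a neighbour in $X$.

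\section{The main proof}
Wagon~\cite{wagon} colours each vertex with a set of one or two of its non-neighbours in a maximum clique. We use the same colours. In a $2K_2$-free graph, the common non-neighbours of an edge $uv$ form a stable set. In a $P_5$-free graph they need not, but each of their components is a module among the non-neighbours of $v$. (This observation is standard, and versions of it are used in~\cite{nss,sss}.) We will shrink such modules to single vertices, and for that we need a weighted statement.

Let $g(n)=n(n+1)/2$. A {\em weighting} of $G$ is a map $p$ from $V(G)$ to the nonnegative integers. We write $p(X)=\sum_{x\in X}p(x)$, and $\omega(G,p)$ for the maximum of $p(L)$ over all cliques $L$. A {\em $p$-colouring} gives each vertex $x$ a set of at least $g(p(x))$ colours, so that adjacent vertices receive disjoint sets. Call $G$ {\em good} if for every weighting $p$, it has a $p$-colouring with at most $g(\omega(G,p))$ colours in total. Induced subgraphs of good graphs are good, since we may use weight zero. We will show that all $P_5$-free graphs are good.

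A vertex outside $X$ is {\em mixed} on $X$ if it has both a neighbour and a non-neighbour in $X$. A {\em module} is a nonempty set on which no vertex is mixed. Two disjoint modules are complete or anticomplete, and a module of a module is a module. We need the following theorems of Seinsche~\cite{seinsche} and Gallai~\cite{gallai}.
\begin{thm}\label{gallai}
Let $G$ be connected and anticonnected, with $|G|\ge2$. Then
\begin{itemize}
\item $G$ is not $P_4$-free; and
\item the maximal members of the set of modules different from $V(G)$ form a partition of $V(G)$.
\end{itemize}
\end{thm}
Conversely, if a graph is not $P_4$-free, then it has a connected, anticonnected module with at least two vertices: take a minimal module that contains an induced $P_4$.

A {\em list assignment} $T$ gives each vertex $x$ a finite set $T(x)$, whose members we call {\em tokens}. We write $T(X)=\bigcup_{x\in X}T(x)$, and for a token $i$ we write $Z_i=\{x:i\in T(x)\}$. The first step is a version of Hall's theorem.

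\begin{thm}\label{hall}
Let $G$ be $P_4$-free, with a weighting $p$ and a list assignment $T$, such that for each token $i$, every component of $Z_i$ is a module of $G$. Let $d$ be the maximum of $p(L)-|T(L)|$ over all cliques $L$. Then there are sets $A(x)\subseteq T(x)$ with $|A(x)|\le p(x)$, for $x\in V(G)$, such that adjacent vertices have disjoint sets, and $\sum_{x\in L}(p(x)-|A(x)|)\le d$ for every clique $L$.
\end{thm}
\Proof
The empty clique shows that $d\ge0$. It suffices to handle the case $d=0$, where the conclusion says that $|A(x)|=p(x)$ for all $x$. Indeed, in general we may add the same $d$ new tokens to every list, apply that case, and then discard the new tokens, each of which is used at most once on any clique.

So let $d=0$. The hypothesis on modules passes to induced subgraphs, and we use induction on $|G|$. We may assume that $G$ is connected and $|G|\ge2$. By \ref{gallai}, its anticomponents $V_1,\ldots,V_k$ satisfy $k\ge2$.

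Call a token $i$ {\em shared} if $Z_i$ meets at least two anticomponents. In that case $Z_i$ is connected, and so is a module. Every vertex outside $Z_i$ has a neighbour in $Z_i$, and therefore is complete to $Z_i$. Hence $Z_i$ is a union of anticomponents.

Let $S_a$ be the set of shared tokens in $T(V_a)$; thus $S_a\subseteq T(x)$ for all $x\in V_a$. Let $d_a\ge0$ be the maximum of $p(L)-|T(L)\setminus S_a|$ over cliques $L\subseteq V_a$, and let $L_a$ attain it. For each $I\subseteq\{1,\ldots,k\}$, the set $L=\bigcup_{a\in I}L_a$ is a clique, and so
$$\sum_{a\in I}\bigl(d_a+|T(L_a)\setminus S_a|\bigr)=p(L)\le|T(L)|\le\Bigl|\bigcup_{a\in I}S_a\Bigr|+\sum_{a\in I}|T(L_a)\setminus S_a|.$$
Thus $\sum_{a\in I}d_a\le|\bigcup_{a\in I}S_a|$. By Hall's theorem there are pairwise disjoint sets $S_a'\subseteq S_a$ with $|S_a'|=d_a$.

For each $a$, remove $S_a\setminus S_a'$ from the lists of the vertices in $V_a$. Now each $G[V_a]$ satisfies the hypotheses with $d=0$, and no token appears in two anticomponents. Applying the inductive hypothesis to each $G[V_a]$ completes the proof of \ref{hall}.~\bbox

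Call a list assignment $T$ {\em coherent} if $T(x)\cap T(y)=T(y)\cap T(z)$ for every induced path $x\dd y\dd z$ with $T(x)\cap T(y)\cap T(z)\ne\emptyset$.

\begin{thm}\label{modules}
Let $T$ be coherent, let $i,j$ be tokens, and let $X\subseteq Z_i$. Then every component of $X\cap Z_j$ is a module of $G[X]$.
\end{thm}
\Proof
If $x\in X$ is mixed on such a component, then $x\notin Z_j$, and there is an induced path $x\dd y\dd z$ with $y,z$ in the component. All three lists contain $i$, while $j$ belongs to $T(y)\cap T(z)$ and not to $T(x)$. This contradicts coherence, and so \ref{modules} holds.~\bbox

The next result is the heart of the argument. It does not assume that $G$ is $P_5$-free.

\begin{thm}\label{lists}
Let $G$ be a graph with a weighting $p$ and a list assignment $T$, such that
\begin{itemize}
\item $T$ is coherent;
\item $G[Z_i]$ is good for every token $i$; and
\item $p(L)\le|T(L)|$ for every clique $L$.
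\end{itemize}
Then $G$ has a $p$-colouring in which every colour given to a vertex $x$ is a subset of $T(x)$ of size one or two.
\end{thm}
\Proof
We use induction on $\sum_x|T(x)|$. If every list is empty then $p$ is zero, so we assume that some list is nonempty. When checking the third condition, it is enough to consider cliques whose vertices all have positive weight.

\step{1}{We may assume that no nonempty set $Z_i$ is $P_4$-free.}
Suppose that $Z_i$ is nonempty and $P_4$-free. By \ref{modules} and \ref{hall}, there are sets $A(x)\subseteq T(x)$ with $|A(x)|=p(x)$, for $x\in Z_i$, that are disjoint for adjacent vertices.

Remove $i$ from every list, and reduce by one each positive weight in $Z_i$. The three conditions still hold; for the third, a clique with positive weights that meets $Z_i$ loses one token and at least one unit of weight. Take the colouring given by the inductive hypothesis, and give each $x\in Z_i$ the additional colours $\{i,j\}$ for $j\in A(x)$. These colours contain $i$, so they have not been used before. Since $g(n)-g(n-1)=n$, we obtain the required $p$-colouring. So (1) holds.

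\medskip
By (1), we may choose a token $i$ and a connected, anticonnected module $M$ of $G[Z_i]$ with $|M|\ge2$. Choose them with $|M|$ minimum. Let $S=\bigcap_{x\in M}T(x)$, so $i\in S$. Let $Y$ be the set of vertices in $N(M)$ whose lists meet $S$.

\step{2}{Every $y\in Y$ is complete to $M$, and satisfies $T(x)\cap T(y)\subseteq S$ for all $x\in M$.}
Suppose that $y$ is mixed on $M$. Since $M$ is connected, there is an induced path $y\dd a\dd b$ with $a,b\in M$. The three lists have a common token in $S$, and so $T(y)\cap T(a)=T(a)\cap T(b)$. Hence $y\in Z_i$, which is impossible since $M$ is a module of $G[Z_i]$. Thus $y$ is complete to $M$.

If $a,b\in M$ are distinct and nonadjacent, then coherence applied to $a\dd y\dd b$ gives $T(a)\cap T(y)=T(b)\cap T(y)$. Since $M$ is anticonnected, the set $T(x)\cap T(y)$ is the same for all $x\in M$, and therefore is contained in $S$. So (2) holds.

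\medskip
Let $d\ge0$ be the maximum of $p(L)-|T(L)\setminus S|$ over all cliques $L\subseteq M$.

\step{3}{There are sets $A(x)\subseteq T(x)\setminus S$ for $x\in M$, disjoint for adjacent vertices, such that $r(x)=p(x)-|A(x)|$ is a weighting of $G[M]$ with $\omega(G[M],r)\le d$.}
Let $C_1,\ldots,C_k$ be the partition of $M$ into maximal proper modules of $G[M]$, given by \ref{gallai}. Each $C_a$ is $P_4$-free, by the minimality of $M$.

We claim that if $C_a$ is complete to $C_b$, then $T(C_a)\cap T(C_b)\subseteq S$. For if $j\in T(C_a)\cap T(C_b)$, then some component of $M\cap Z_j$ meets both $C_a$ and $C_b$. By \ref{modules} this component is a module of $G[M]$, and so it equals $M$. Thus $j\in S$, as claimed.

Let $d_a$ be the maximum of $p(L)-|T(L)\setminus S|$ over cliques $L\subseteq C_a$, and let $L_a$ attain it. By \ref{modules}, we may apply \ref{hall} to each $G[C_a]$ with the lists $T(x)\setminus S$; let $A(x)$ be the resulting sets. By the claim, they are disjoint for all adjacent pairs in $M$.

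Let $L\subseteq M$ be a clique, and let $I=\{a:L\cap C_a\ne\emptyset\}$. The sets $C_a\;(a\in I)$ are pairwise complete. So $L^*=\bigcup_{a\in I}L_a$ is a clique, and the sets $T(L_a)\setminus S\;(a\in I)$ are pairwise disjoint. Consequently
$$r(L)\le\sum_{a\in I}d_a=p(L^*)-|T(L^*)\setminus S|\le d.$$
So (3) holds.

\medskip
Let $G'$ be obtained from $G$ by adding a new vertex $m$ with neighbour set $Y$. Define $T'(m)=S$ and $p'(m)=d$. For $x\in M$, define
$$T'(x)=T(x)\setminus S,\qquad p'(x)=\max(p(x)-|S|,0).$$
All other vertices keep their lists and weights. Let $Z_j'$ be the set of vertices of $G'$ whose new list contains $j$.

\step{4}{$G',p',T'$ satisfy the three conditions of the theorem.}
Fix $x_0\in M$. If $j\in S$, then $Z_j'=(Z_j\setminus M)\cup\{m\}$. By (2), replacing $m$ by $x_0$ maps $G'[Z_j']$ isomorphically onto an induced subgraph of $G[Z_j]$, and for each edge it preserves the intersection of the lists of its ends. If $j\notin S$, then $Z_j'=Z_j$. This gives the second condition, and it gives coherence for paths whose lists have a common token in $S$.

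Now let $x\dd y\dd z$ be an induced path within $Z_j'$, where $j\notin S$. It is a path of $G$, and $T(x)\cap T(y)=T(y)\cap T(z)$. If $y\in M$, then both sides lose their members in $S$. If the path avoids $M$, then neither side changes. In the remaining case $y\in N(M)$, and $y$ shares the token $j\notin S$ with a vertex of $M$. Then $y\notin Y$ by (2), so $T(y)\cap S=\emptyset$, and again neither side changes. Thus $T'$ is coherent.

Finally, let $L$ be a clique of $G'$ on which $p'$ is positive. We may assume that $L$ meets $M\cup\{m\}$. If $L$ meets $M$, then $m\notin L$, and
$$p'(L)\le p(L)-|S|\le|T(L)|-|S|\le|T'(L)|.$$
If $m\in L$, let $L_1=L\setminus\{m\}\subseteq Y$, and let $L_0\subseteq M$ be a clique attaining $d$. By (2), $L_0\cup L_1$ is a clique of $G$. Hence
$$p(L_0)+p(L_1)\le|T(L_0)\cup T(L_1)|\le|T(L_0)\setminus S|+|S\cup T(L_1)|,$$
and so $p'(L)=d+p(L_1)\le|S\cup T(L_1)|=|T'(L)|$. So (4) holds.

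\medskip
The total length of the lists has dropped by $(|M|-1)|S|>0$. By (4) and the inductive hypothesis, $G'$ has a $p'$-colouring $\phi$ of the required kind. The set $\phi(m)$ consists of at least $g(d)$ subsets of $S$. Since $M\subseteq Z_i$, the graph $G[M]$ is good, and so by (3) it has an $r$-colouring $\psi$ with colours from $\phi(m)$.

Give each $y\in V(G)\setminus M$ the colours in $\phi(y)$. Give each $x\in M$ the following three sets of colours:
\begin{itemize}
\item $\psi(x)$, whose members are subsets of $S$;
\item $\phi(x)$, whose members are subsets of $T(x)\setminus S$; and
\item all pairs $\{s,j\}$ with $s\in S$ and $j\in A(x)$.
\end{itemize}
Colours of different types are distinct. So $x\in M$ receives at least $g(r(x))+g(p'(x))+|S|(p(x)-r(x))$ colours. This is at least $g(p(x))$, because
$$g(p(x))-g(p'(x))=\sum_{n=1}^{p(x)}\min(n,|S|)\le g(r(x))+|S|(p(x)-r(x)).$$

Adjacent vertices that are both in $M$, or both outside $M$, have no common colour. Suppose that $x\in M$ and $y\in N(M)$ have a common colour and are adjacent. This colour is a subset of $T(x)\cap T(y)$. If $y\in Y$, then by (2) it is a subset of $S$, and so belongs to $\phi(m)\cap\phi(y)$. If $y\notin Y$, then it is disjoint from $S$, and so belongs to $\phi(x)\cap\phi(y)$. Both are impossible. This completes the proof of \ref{lists}.~\bbox

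Taking all weights equal to one in the next result gives \ref{main}.

\begin{thm}\label{good}
Every $P_5$-free graph is good.
\end{thm}
\Proof
Let $G$ be $P_5$-free. By induction on $|G|$, we may assume that all its proper induced subgraphs are good, that $G$ is connected, and that $|G|\ge2$. Let $p$ be a weighting, let $w=\omega(G,p)$, and let $K$ be a clique with $p(K)=w$.

Create $w$ tokens, with $p(v)$ of them {\em owned} by $v$ for each $v\in K$. For $x\in V(G)$, let $T(x)$ be the set of tokens whose owner is not adjacent to $x$. (In particular, $T(x)$ contains any tokens owned by $x$.) We check the conditions of \ref{lists}.

Suppose that $T$ is not coherent. Then there are an induced path $x\dd y\dd z$, a token in $T(x)\cap T(y)\cap T(z)$ with owner $v$, and a token in $(T(y)\cap T(z))\setminus T(x)$ with owner $u$. The vertex $v$ has no neighbour in $\{x,y,z\}$, and the only neighbour of $u$ in $\{x,y,z\}$ is $x$, with $u$ not adjacent to $z$. It follows that $u,v,x,y,z$ are distinct. Since $u,v\in K$, the path $v\dd u\dd x\dd y\dd z$ is induced, a contradiction.

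If $v$ owns the token $i$, then $Z_i=V(G)\setminus N(v)\ne V(G)$, and so $G[Z_i]$ is good.

If $L$ is a clique, then the vertices of $K$ adjacent to every vertex of $L$ have total weight $w-|T(L)|$. They lie outside $L$ and form a clique with it, so $p(L)\le|T(L)|$.

By \ref{lists}, $G$ has a $p$-colouring whose colours are sets of one or two tokens. There are $w+\binom w2=g(w)$ such sets, and \ref{good} follows.~\bbox

\section{Longer paths}
To prove \ref{paths}, we partition a $P_t$-free graph into polynomially many sets, each with clique number smaller by a constant factor. The basic move is that of Gy\'arf\'as's path argument~\cite{gyarfas87}. As in~\cite{cpst,sss}, sets with more than half the clique number play a special role.

Fix a graph $G$, and let $w=\omega(G)\ge2$. For $v\in V(G)$ and $D\subseteq V(G)$, let $\rho(v,D)$ be the maximum number of edges in an induced path that starts at $v$ and has all its other vertices in $D$. (We allow $v\in D$.) This cannot increase when $D$ shrinks, and it is positive exactly when $v$ has a neighbour in $D$. For an integer $s\ge0$, we make the following definitions.
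\begin{itemize}
\item $N_s(D)$ is the set of vertices $v\in V(G)$ with $1\le\rho(v,D)\le s$.
\item An {\em $s$-piece} of a set $C$ is a connected set $D\subseteq C$ such that $\rho(v,D)\le s$ for all $v\in C\setminus D$.
\item For $R\subseteq V(G)$, a set $D$ is {\em $(R,s)$-solid} if for every clique $K\subseteq N_s(D)$, including the empty one, some clique in $R\cap D$ of size more than $w/2$ is complete to $K$.
\item A set is {\em $s$-small} if it is the union of $(w+2)^s$ sets (possibly empty), each with clique number at most $w-w/(2\cdot s!)$.
\end{itemize}
An $s$-piece of an $s$-piece of $C$ is an $s$-piece of $C$, and every $s$-piece is an $(s+1)$-piece. Single vertices are $s$-small, and so is any union of pairwise anticomplete $s$-small sets.

Say that $s$ is {\em valid} if for every connected set $B$ and every $R\subseteq B$, either $R$ is $s$-small or some $s$-piece of $B$ is $(R,s)$-solid. We will show that every $s$ is valid. First we show how validity is used.

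\begin{thm}\label{uncross}
Let $s\ge0$ be valid, let $C$ be connected, and let $R\subseteq V(G)$. Then there is a set $\mathcal D$ of pairwise anticomplete $s$-pieces of $C$, each different from $C$, with the following property. If $H$ is the set of vertices of $C$ in no member of $\mathcal D$, then $(R\cap H)\setminus N(v)$ is $s$-small for every $v\in N_{s+1}(C)$.
\end{thm}
\Proof
Choose a set $\mathcal D$ of pairwise anticomplete $s$-pieces $D$ of $C$, each with $D\ne C$ and $\omega(N(D)\cap C)\le w/2$, such that the union of $\mathcal D$ is maximal. (Possibly $\mathcal D=\emptyset$.) Suppose that $R'=(R\cap H)\setminus N(v)$ is not $s$-small, for some $v\in N_{s+1}(C)$.

There is a component $B$ of $C\setminus N(v)$ such that $R'\cap B$ is not $s$-small. Then $|B|\ge2$, and so $v\notin B$. Also $B\ne C$, since $v$ has a neighbour in $C$. Every $u\in N(B)\cap C$ is adjacent to $v$, and so an induced path from $u$ into $B$ can be extended by $v$. Thus $\rho(u,B)\le\rho(v,C)-1\le s$, and $B$ is an $s$-piece of $C$.

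Since $s$ is valid, some $s$-piece $D'$ of $B$ is $(R'\cap B,s)$-solid. It is an $s$-piece of $C$, different from $C$, and it meets $R'$. Moreover $N(D')\cap C\subseteq N_s(D')$. So every clique in $N(D')\cap C$ is complete to a clique of size more than $w/2$, and therefore $\omega(N(D')\cap C)\le w/2$.

Let $D\in\mathcal D$, and suppose that there exists $y\in D\cap N(D')$. Then $y$ is complete to a clique in $R'$ of size more than $w/2$. Since $R'\subseteq H$, this clique lies in $N(D)\cap C$, a contradiction. Thus $D\cap N(D')=\emptyset$. Since $D$ is connected, it is either contained in $D'$ or anticomplete to $D'$.

We may therefore add $D'$ to $\mathcal D$ and remove the members that it contains. Because $D'$ meets $H$, this enlarges the union of $\mathcal D$, a contradiction. So \ref{uncross} holds.~\bbox

\begin{thm}\label{valid}
Every integer $s\ge0$ is valid.
\end{thm}
\Proof
Let $B$ be connected, let $R\subseteq B$, and suppose that no $s$-piece of $B$ is $(R,s)$-solid. We must show that $R$ is $s$-small. If $s=0$, then $B$ itself is not $(R,0)$-solid; since $N_0(B)=\emptyset$, this says that $\omega(R)\le w/2$, as required. So let $s\ge1$, and assume inductively that $0,\ldots,s-1$ are valid. Put $\delta=w/(2\cdot s!)$.

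Let $C$ be an $s$-piece of $B$. Its {\em level} is the least $j\in\{1,\ldots,s\}$ for which there is a clique $K\subseteq N_j(C)$ such that the set of vertices of $R\cap C$ complete to $K$ has clique number at most $w-j\delta$. The level exists, because $C$ is not $(R,s)$-solid and $s\delta\le w/2$.

\step{1}{If $C$ has level $j$, then every clique in $N_{j-1}(C)$ has size at most $(j-1)\delta$.}
If $j=1$ then $N_{j-1}(C)$ is empty. If $j\ge2$, then the vertices complete to a larger clique would form a set with clique number less than $w-(j-1)\delta$, contrary to the minimality of $j$. So (1) holds.

\medskip
For each $s$-piece $C$ of $B$, with level $j$ say, apply \ref{uncross} with $j-1$ in place of $s$. Let $\mathcal D(C)$ and $H(C)$ be the result. Define $n_j=(w+1)(w+2)^{j-1}$.

\step{2}{If $C$ has level $j$, then $R\cap H(C)$ can be partitioned into $n_j$ sets (possibly empty), each with clique number at most $w-j\delta$.}
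Let $K$ be as in the definition of level. The vertices of $R\cap H(C)$ complete to $K$ form one of the sets. Every other vertex of $R\cap H(C)$ lies in $(R\cap H(C))\setminus N(v)$ for some $v\in K$. There are at most $w$ such sets, and each is $(j-1)$-small. Since $w/(2\cdot(j-1)!)\ge j\delta$ and $1+w(w+2)^{j-1}\le n_j$, (2) follows.

\medskip
Form a rooted tree with root $B$, in which the children of a node $C$ are the members of $\mathcal D(C)$. They are proper subsets of $C$ and are $s$-pieces of $B$, so the tree is well-defined and finite. The sets $H(C)$, over all nodes $C$, partition $B$. Two nodes are anticomplete unless one is an ancestor of the other.

Give each $x\in R$ the label $(j,a)$, where $x\in H(C)$, the level of $C$ is $j$, and $x$ lies in the $a$th set of the partition given by (2). The number of labels is at most $n_1+\cdots+n_s=(w+2)^s-1$.

\step{3}{If all vertices of a nonempty clique $L\subseteq R$ have the same label $(j,a)$, then $|L|\le w-\delta$.}
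The nodes $C$ for which $H(C)$ meets $L$ all have level $j$, and they lie on one path from the root. Let $C$ be the one furthest from the root. By (2), $|L\cap H(C)|\le w-j\delta$.

Let $y\in L\setminus H(C)$. Then $y\in H(C')$ for some proper ancestor $C'$ of $C$ with level $j$. The child $D$ of $C'$ that includes $C$ is a $(j-1)$-piece of $C'$, and $y\in C'\setminus D$. Hence $\rho(y,C)\le\rho(y,D)\le j-1$. Since $y$ has a neighbour in $C$, it follows that $y\in N_{j-1}(C)$. By (1), $|L\setminus H(C)|\le(j-1)\delta$, and adding the two bounds gives (3).

\medskip
By (3), the labels show that $R$ is $s$-small. This completes the proof of \ref{valid}.~\bbox

\begin{thm}\label{divide}
Let $t\ge3$, and let $G$ be $P_t$-free with $w=\omega(G)\ge2$. Then $V(G)$ is the union of $(w+2)^{t-2}$ sets, each with clique number at most $\bigl(1-\frac1{2(t-2)!}\bigr)w$.
\end{thm}
\Proof
Let $s=t-2$. It suffices to show that each component $B$ of $G$ is $s$-small. If not, then by \ref{valid} with $R=B$, some $s$-piece $D$ of $B$ is $(B,s)$-solid. In particular $\omega(D)>w/2\ge1$.

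Let $K$ be a maximum clique of $G[D]$. Each vertex of $K$ has a neighbour in $D$, and every induced path of $G$ has at most $s$ edges, so $K\subseteq N_s(D)$. But no vertex of $D$ is complete to $K$, contradicting solidity. So \ref{divide} holds.~\bbox

It remains to iterate. Here is \ref{paths} again.

\begin{thm}\label{paths2}
Let $t\ge3$ and $c=4(t-1)!$. Every non-null $P_t$-free graph $G$ satisfies $\chi(G)\le\omega(G)^{c\log_2\omega(G)}$.
\end{thm}
\Proof
Let $w=\omega(G)$ and $\ell=\log_2w$. We show by induction on $w$ that $\log_2\chi(G)\le c\ell^2$. This is clear if $w=1$, so let $w\ge2$, and put $\varepsilon=1/(2(t-2)!)$.

Since $w+2\le w^2$, \ref{divide} covers $V(G)$ by at most $w^{2(t-2)}$ nonempty sets $X$, each with
$$0\le\log_2\omega(X)\le\ell+\log_2(1-\varepsilon)\le\ell-\varepsilon.$$
By the inductive hypothesis,
$$\log_2\chi(G)\le2(t-2)\ell+c(\ell-\varepsilon)^2\le c\ell^2+\bigl(2(t-2)-c\varepsilon\bigr)\ell.$$
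Since $c\varepsilon=2(t-1)$, this is at most $c\ell^2$, and \ref{paths2} follows.~\bbox

\end{document}
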